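\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\def\R{\mathbb R}\def\Z{\mathbb Z}
\def\T{\mathcal T}\def\L{\mathcal L}\def\H{\mathcal H}
\def\G{\mathcal G}\def\B{\mathcal B}\def\N{\mathcal N}\def\D{\mathcal D}
\def\pa{\partial}\def\eps{\varepsilon}\def\d{\,\mathrm d}

\begin{document}

\title{Damping versus oscillations for non-radial perturbations\\ of self-gravitating galaxies}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We linearise the three-dimensional gravitational Vlasov-Poisson system about compactly supported isotropic steady states. There is no external mass and no symmetry assumption on the perturbation. We prove that for a generic steady state, in the sense of Baire, all non-radial perturbations Landau damp, whatever the regularity at the vacuum boundary. Genericity cannot be dropped: arbitrarily close to every King model and every polytrope there is a smooth, nonlinearly stable steady state with an undamped dipole mode.

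The damping comes from the centre of the galaxy. A light nucleus deflects nearly radial orbits through all angles, which makes every frequency resonant. The oscillation comes from the most slowly precessing orbits at the edge.
\end{abstract}

\tableofcontents

\section{Introduction}

Lynden-Bell~\cite{LyB} proposed that galaxies relax by a gravitational form of Landau damping. Had\v zi\'c, Rein, Schrecker and Straub~\cite{HRSS} proved linear damping for light shells of stars with a fixed modulus of angular momentum, orbiting a fixed point mass, under radial perturbations. They found that it occurs exactly when the steady state is $C^1$ at the vacuum boundary.

A real galaxy is held together by its own gravity, and most of its perturbations are not radial. A non-radial perturbation feels two orbital frequencies, so its continuous spectrum is much larger. Embedded eigenvalues then have to be excluded at thresholds whose location is unknown, and without a small coupling constant. In this paper we treat non-radial perturbations of the system
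\begin{equation}\label{E:VP}
\pa_tf+v\cdot\nabla_xf-\nabla U\cdot\nabla_vf=0,\qquad \Delta U=4\pi\rho,\qquad \rho=\int f\d v,
\end{equation}
where $x,v\in\R^3$ and $U\to0$ at infinity.

Let $\Phi$ be the set of \emph{profiles} $\varphi\in C([0,\infty[)\cap C^\infty(]0,\infty[)$ with $\varphi(0)=0$ and $\varphi'>0$, extended by zero to negative arguments. We give $\Phi$ the topology of locally uniform convergence on $[0,\infty[$ together with $C^\infty_{\rm loc}$ convergence on $]0,\infty[$. We consider steady states
\[
f=\varphi(\eta),\qquad \eta=E_0-E=y(r)-\tfrac12|v|^2,\qquad y=E_0-U,\qquad r=|x|,
\]
where $E$ is the particle energy and $E_0$ is the cut-off energy. The Poisson equation becomes
\begin{equation}\label{E:ODE}
y''+\frac2r\,y'=-4\pi g(y),\qquad g(y):=4\sqrt2\,\pi\int_0^{y_+}\varphi(s)\sqrt{y-s}\d s,\qquad \rho=g(y).
\end{equation}
A \emph{regular galaxy} is a solution with $0<y(0)<\infty$ and $y'(0)=0$ which has a zero $R$. The King models $\varphi(s)=e^s-1$ and the polytropes $\varphi(s)=s^k$, $0<k<\frac72$, are examples~\cite{BT,RR}. Regular galaxies are nonlinearly orbitally stable under general perturbations~\cite{LMR}.

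We identify a regular galaxy with the point $G=(\varphi,R,U)$ of the completely metrisable space
\[
\Phi\times\;]0,\infty[\;\times\big(\dot H^1(\R^3)\setminus\{0\}\big),
\]
on which we fix a compatible metric $d$. Let $\G$ be the closure of the set of regular galaxies. Its elements, which we call \emph{galaxies}, are compactly supported steady states of finite mass and finite potential energy. They contain no point mass, but their density may be unbounded at the origin (Lemma~\ref{L:BASIC}). For $\varphi_*\in\Phi$ and $Y\ge0$, let $\G(\varphi_*,Y)$ be the closure of the set of regular galaxies with $\varphi=\varphi_*$ on $[0,Y]$. These are Baire spaces, and $\G(\varphi_*,0)=\G$.

Write a linear perturbation as $F=\varphi'(\eta)h$ on $\Omega:=\{\eta>0\}$. Then $\pa_th+\T(h+U_F)=0$, where $\T:=v\cdot\nabla_x-\nabla U\cdot\nabla_v$ and $U_F$ is the potential of $F$. Following Antonov~\cite{An}, the part $u$ of $h$ which is odd in $v$ solves
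\begin{equation}\label{E:LIN}
\pa_t^2u+\L u=0,\qquad \L u:=-\T(\T u+\psi_u).
\end{equation}
Here $\psi_u=-\pa_tU_F$ is the decaying solution of
\[
\Delta\psi_u=4\pi\operatorname{div}j_u,\qquad j_u:=\int\varphi'(\eta)\,u\,v\d v .
\]
Let $H:=L^2(\Omega,\varphi'(\eta)\d x\d v)$, with norm $\|\cdot\|$ and inner product $\langle\cdot,\cdot\rangle$. Let $\H\subset H$ consist of the functions which are odd in $v$ and have mean zero under the rotations $(x,v)\mapsto(Qx,Qv)$. Every perturbation splits uniquely into a radial part and a \emph{non-radial} part of this kind, and the two parts evolve independently.

In Section~\ref{S:LIN} we realise $\L$ as a non-negative self-adjoint operator on $\H$. The Galilean boosts $v_1,v_2,v_3$ lie in its kernel. We remove them by working in $\H_0:=\H\cap\{v_1,v_2,v_3\}^\perp$, the space of perturbations with zero total momentum. Our notion of damping is that of~\cite[Def.~1.1]{HRSS}, with the field measured away from the origin.

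\begin{definition}[Non-radial Landau damping]\label{D:LD}
A galaxy \emph{damps non-radial perturbations} if every solution of~\eqref{E:LIN} with $u(0)\in\mathrm D(\L^{1/2})\cap\H_0$ and $\pa_tu(0)\in\H_0$ satisfies
\begin{equation}\label{E:LD}
\lim_{\tau\to\infty}\frac1\tau\int_0^\tau\|\nabla\psi_{u(t)}\|^2_{L^2(|x|>\delta)}\d t=0\qquad\text{for every }\delta>0 .
\end{equation}
\end{definition}

\begin{theorem}[Generic relaxation vs.\ oscillation]\label{T:MAIN}
\leavevmode
\begin{enumerate}
\item[(a)] For every $\varphi_*\in\Phi$ and $Y\ge0$, the galaxies which damp non-radial perturbations contain a dense $G_\delta$ subset of $\G(\varphi_*,Y)$. In particular, the generic galaxy in $\G$ damps non-radial perturbations.
\item[(b)] Let $f$ be a regular galaxy, $\delta>0$ and $0<k\le\frac12$. There is a regular galaxy $\tilde f$ with
\[
\iint(1+|v|^2)\,|\tilde f-f|\d x\d v<\delta,\qquad \tilde\varphi(s)=\eps s^k\ \text{ near }s=0\text{ for some }\eps>0,
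\]
which does not damp. More precisely, its operator $\L$ has a positive eigenvalue with an eigenfunction $u$ such that $\psi_u=\psi(r)\,x_3/r\not\equiv0$. The same holds for all regular galaxies whose profile and central value $y(0)$ are close enough to those of $\tilde f$. Some of these belong to $C_c^\infty(\R^6)$.
\end{enumerate}
\end{theorem}

Thus every King model and every polytrope is an $L^1$ limit of galaxies of each kind. In~(a) the profile can be kept equal to that of the given model on an arbitrarily long interval $[0,Y]$. In particular the regularity at the vacuum boundary, which decides the matter in~\cite{HRSS}, plays no role in~(a). Applying~(a) to the galaxies of~(b) shows that their oscillation can be destroyed by changing the profile only at arbitrarily high binding energies.

The theorem is linear, gives no rate, and does not concern the radial part of a perturbation. It does not decide whether an individual King model damps. The topology of $\G$ does not control the density at the origin, and the typical galaxy produced by our proof has infinitely many nested nuclei of rapidly decreasing mass. We do not prove a converse to~(b) for $k>\frac12$.

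To our knowledge, the earlier rigorous results on damping and oscillation around such equilibria assume spherical or plane symmetry of the perturbation. Oscillating modes were studied through a Birman-Schwinger principle by Mathur~\cite{Ma} and in~\cite{HRS,Ku,MRV}. Had\v zi\'c and Schrecker~\cite{HS} obtained decay rates for light radial shells around a point mass. Weder~\cite{Wed} proved decay on the absolutely continuous subspace in plane symmetry. Chaturvedi and Luk~\cite{CL} proved long-time nonlinear phase mixing near vacuum in a Kepler potential.

On the physics side, Weinberg~\cite{Wei} found weakly damped dipole (``sloshing'') modes of King models numerically; see also~\cite{HBV,FP}. Lau and Binney~\cite{LB} describe the modes of stable isotropic systems as a pure continuum. Part~(b) shows that a sloshing mode can be a true eigenfunction. Tremaine~\cite{Tr} pointed out a gap below the slowest precession frequency in nearly Keplerian anisotropic clusters and searched it numerically. The observation that a central mass scatters the orbits passing close to it is due to Gerhard and Binney~\cite{GB}. The use of Baire category to determine spectral type is in the spirit of Simon~\cite{Si}.

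Section~\ref{S:OVERVIEW} outlines the proof, and Section~\ref{S:STST} sets up the steady states and the operator $\L$. Section~\ref{S:ABSENCE} shows that light nuclei suppress eigenfunctions. Section~\ref{S:GAP} produces the dipole mode. Theorem~\ref{T:MAIN} is proved in Section~\ref{S:PROOF}. Appendix~\ref{S:APP} constructs the nuclei and halos that we need.

\section{An overview of the proof}\label{S:OVERVIEW}

An orbit has a radial period $T$, during which its polar angle advances by $\Theta$. A potential of spherical harmonic degree $l$ and frequency $\omega$ resonates with the orbit if
\begin{equation}\label{E:RES}
\omega T+p\,\Theta\in2\pi\Z\qquad\text{for some }p\in\{-l,-l+2,\dots,l\}.
\end{equation}

{\bf Generic absence of eigenfunctions (Section~\ref{S:ABSENCE}).}
The potential of an eigenfunction integrates to zero along every resonant orbit. This needs no non-degeneracy of the frequencies. In general there are too few resonant orbits for it to force the potential to vanish.

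Now put a very compact nucleus of mass $\mu\ll1$ at the centre. At fixed energy, as the angular momentum decreases from $L\gg\mu$ to $L\ll\mu$, the angle $\Theta$ sweeps through $]\pi,2\pi[$ while $T$ hardly changes. For $l\ge1$, condition~\eqref{E:RES} can therefore be met at almost every energy. As $\mu\to0$ the resonant orbits become radial, and the resonance conditions become an Abel equation with only the trivial solution.

For $l=1$ the nucleus itself may oscillate, which adds one unknown to this equation. We eliminate it with the explicit function $U'(r)-\omega^2r$, which describes a rigid oscillation of the whole galaxy in a uniform field.

{\bf Existence of a dipole mode (Section~\ref{S:GAP}).}
For a regular galaxy the transport spectrum in degree $l=1$ has a gap below the smallest precession frequency $(2\pi-\Theta)/T$. The translation mode at frequency zero obstructs the usual Birman-Schwinger argument. The same explicit function lets us replace the problem in $\R^3$ by a Dirichlet problem in the support, which has no translation mode. If the slowest orbit is neither circular nor radial, the Birman-Schwinger norm diverges at the edge of the gap for $k\le\frac12$. A faint extended halo creates such an orbit.

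\section{Steady states and linearisation}\label{S:STST}

\subsection{Basic properties}

We write
\[
m:=r^2U',\qquad \gamma^2:=\frac m{r^3},\qquad \kappa^2:=\gamma^2+4\pi\rho,\qquad V:=4\pi g'(y)=4\pi\int\varphi'(\eta)\d v .
\]
Since $g'(y)=2\sqrt2\,\pi\int_0^{y_+}\varphi(s)(y-s)^{-1/2}\d s$, locally uniform convergence of profiles implies convergence of $g$ in $C^1_{\rm loc}(\R)$. Hence regular solutions of~\eqref{E:ODE} depend continuously on $\varphi$ and $y(0)$. Their zero $R$ is simple, so it persists under small changes of these data.

\begin{lemma}\label{L:BASIC}
For every galaxy, $U\in C^3(]0,\infty[)$, the function $y=U(R)-U$ solves~\eqref{E:ODE} for $r>0$, and
\[
m(r)=4\pi\int_0^rs^2\rho\d s>0,\qquad 0\le4\pi\rho\le3\gamma^2,\qquad |U''|\le\frac{2U'}r .
\]
If $G_j\to G$ in $\G$, then $y_j$, $m_j$ and $V_j$ converge uniformly on $[\delta,\infty[$ for each $\delta>0$, and $f_j\to f$ in $L^1(\R^6)$.
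\end{lemma}

\begin{proof}
Radial functions which converge in $\dot H^1$ converge uniformly on $[\delta,\infty[$. Hence so do $y_j$, $\rho_j=g_j(y_j)$ and $V_j$, and then $m_j$. Taking the $G_j$ regular, we see that the limit solves~\eqref{E:ODE}. Its function $m$ is non-negative and non-decreasing with $\int m^2r^{-2}\d r<\infty$, so $m(0+)=0$. Since $U\ne0$ we have $m(R)>0$, so $y$ and $\rho$ are positive on $]0,R[$.

The inequalities follow because $\rho$ is non-increasing and $U''=4\pi\rho-2U'/r$. Finally, $f_j\to f$ almost everywhere and the masses converge, which gives $L^1$ convergence.
\end{proof}

\subsection{Particle motions}

Let $L:=|x\wedge v|$ and $\Omega':=\Omega\cap\{L>0\}$. This set has full measure in $\Omega$, and the characteristic flow is $C^2$ and complete on it. The squared radial velocity
\[
w^2=2(y(r)-\eta)-L^2/r^2
\]
is a strictly concave function of $1/r$. A non-circular orbit therefore oscillates between two simple zeros $r_-<r_+$ of $w^2$. By the implicit function theorem,
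\[
T:=2\int_{r_-}^{r_+}\frac{\d r}{w},\qquad \Theta:=2\int_{r_-}^{r_+}\frac{L\d r}{r^2w}
\]
are $C^2$ functions of $(\eta,L)$.

Let $r(t),\vartheta(t)$ be the polar coordinates of the orbit in the plane $x_3=0$ which starts at its apocentre with $\vartheta(0)=0$. Every other orbit with the same $(\eta,L)$ arises from it by a rotation $Q\in SO(3)$. In the coordinates $(\eta,L,t,Q)$,
\begin{equation}\label{E:COORD}
\T=\pa_t,\qquad \d x\d v=8\pi^2L\d L\d\eta\d t\d Q,\qquad (T,Q)\sim(0,QR_\Theta).
\end{equation}
Here $R_\beta$ is the rotation by $\beta$ about the $x_3$-axis and $\d Q$ is the normalised Haar measure. We call $\varpi:=(2\pi-\Theta)/T$ the \emph{precession frequency}.

\begin{lemma}\label{L:ORBITS}
For a regular galaxy, $T$ and $\Theta$ extend continuously to the compact set of pairs $0\le r_-\le r_+$ with $\eta\ge0$, and they depend continuously on the profile and on $y(0)$. On this set $T\le2\pi/\gamma(R)$ and $\pi\le\Theta<2\pi$. If $r_-=0$ then $\Theta=\pi$, and on circular orbits $\varpi=\kappa-\gamma$. If $0<r_-<r_+$, then
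\begin{equation}\label{E:PREC}
\Big(\frac{L^2}{r_-}-m(r_-)\Big)\sin\frac\Theta2=\int_{r_-}^{r_+}4\pi\rho\,r^2\sin\vartheta\d r,\qquad \vartheta\in[0,\Theta/2].
\end{equation}
\end{lemma}

\begin{proof}
Put $s=r^2$ and $P(s)=sU(\sqrt s)$, so that $P''=\kappa^2/4$. Then
\[
\dot s^2=8sE-8P(s)-4L^2=(s-s_-)(s_+-s)K(s),
\]
where $K(s)$ is eight times the second divided difference $P[s_-,s,s_+]$. So $K(s)$ is an average of the continuous non-increasing function $\kappa^2$, and it is non-increasing in $s$. Setting $s=0$ gives $4L^2=s_-s_+K(0)$. Hence
\[
T=\int_{s_-}^{s_+}\frac{2\,K(s)^{-1/2}\d s}{\sqrt{(s-s_-)(s_+-s)}},\qquad
\Theta=\int_{s_-}^{s_+}\sqrt{\frac{K(0)}{K(s)}}\;\frac{\sqrt{s_-s_+}\d s}{s\sqrt{(s-s_-)(s_+-s)}} .
\]
The second factor in the last integral is a measure of mass $\pi$, which concentrates at $0$ as $s_-\to0$. On a circular orbit $K(s_\pm)=\kappa^2$ and $K(0)=4\gamma^2$. This proves everything except~\eqref{E:PREC} and the bound $\Theta<2\pi$ for $0<r_-<r_+$.

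As a function of $\vartheta$, the quantity $\sigma=1/r$ solves $\sigma''+\sigma=m/L^2$. So $q=\sigma'$ solves
\[
q''+(1+4\pi\rho r^4/L^2)\,q=0,
\]
and $0$ and $\Theta/2$ are consecutive zeros of $q$. Sturm comparison gives $\Theta<2\pi$. Multiplying the equation by $\sin\vartheta$ and integrating gives~\eqref{E:PREC}.
\end{proof}

\subsection{Linearisation}\label{S:LIN}

We have $\int\varphi'v_iv_j\d v=\rho\,\delta_{ij}$, and hence $|j_u|^2\le\rho\int\varphi'u^2\d v$. So $u\mapsto j_u$ is bounded from $H$ to $L^1$, and $u\mapsto\psi_u$ is continuous from $H$ to $L^1_{\rm loc}$.

Fix an orthonormal basis of real spherical harmonics $\mathcal Y$, of degrees $l=l(\mathcal Y)$. For $u\in\H$ we expand $\psi_u=\sum_{l\ge1}\psi^{\mathcal Y}(r)\,\mathcal Y$ and call the $\psi^{\mathcal Y}$ the \emph{coefficients} of $\psi_u$. For $r\ge R$ each of them is a multiple of $r^{-l-1}$. For $l=1$ the multiple is proportional to a component of the momentum $\langle u,v\rangle$. Thus
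\begin{equation}\label{E:DIPOLE}
\psi^{\mathcal Y}(r)=0\qquad\text{if }u\in\H_0,\ l=1,\ r\ge R .
\end{equation}
Define
\[
D_l(\psi):=\int_0^\infty\Big[\frac{m^2}{r^2}\Big|\Big(\frac\psi{U'}\Big)'\Big|^2+(l^2+l-2)\,\psi^2\Big]\d r .
\]
The identity in the next lemma is the classical Antonov-Lebovitz argument; see~\cite[Ch.~5]{BT}.

\begin{lemma}[Properties of $\L$]\label{L:L}
On $\D:=(C_c^2(\Omega')\cap\H)+\operatorname{span}\{v_1,v_2,v_3\}$ the operator $\L$ is symmetric and non-negative, and $\L v_i=0$. Denote its Friedrichs extension again by $\L$. For $u\in\mathrm D(\L^{1/2})$, the distribution $z:=\T u+\psi_u$ on $\Omega'$ lies in $H$, and
\begin{gather}
\|z\|^2+\frac1{4\pi}\sum_{\mathcal Y}D_l(\psi^{\mathcal Y})\le\|\L^{1/2}u\|^2,\label{E:ENERGY}\\
\Delta\psi_u+V\psi_u=S:=4\pi\int\varphi'z\d v\quad\text{for }x\neq0,\qquad S^2\le4\pi V\int\varphi'z^2\d v.\label{E:ELL}
\end{gather}
If $\L u=\omega^2u$, then $\T z=-\omega^2u$ on $\Omega'$. For a regular galaxy, $\mathrm D(\L)=\mathrm D(\T^2)\cap\H$ and $\L$ is given by~\eqref{E:LIN}.
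\end{lemma}

\begin{proof}
Let $u,\tilde u\in C^2_c(\Omega')\cap\H$. Since $\int\varphi'\T u\d v=\operatorname{div}j_u$,
\[
\langle\L u,\tilde u\rangle=\langle\T u,\T\tilde u\rangle-\frac1{4\pi}\int\nabla\psi_u\cdot\nabla\psi_{\tilde u}\d x,\qquad
\langle\L u,u\rangle=\|z\|^2+\frac1{4\pi}\int\big(|\nabla\psi_u|^2-V\psi_u^2\big)\d x .
\]
Differentiating the Poisson equation gives $(r^2U'')'-2U'+Vr^2U'=0$. Integration by parts with this identity turns the last integral into $\sum D_l(\psi^{\mathcal Y})$. The boundary terms $r^2(\psi^{\mathcal Y})^2U''/U'$ vanish, because $|U''|\le2U'/r$ and $\psi_u$ is harmonic near $0$ and near infinity. This gives equality in~\eqref{E:ENERGY}.

For $u=v_i$ we have $\psi_u=\pa_iU$. So $z=0$, and the only non-zero coefficients have $l=1$ and are multiples of $U'$. Moreover, for $\tilde u$ as above,
\[
\langle\L\tilde u,v_i\rangle=-\int\Big(\frac1{4\pi}\pa_iU\,\Delta\psi_{\tilde u}+\rho\,\pa_i\psi_{\tilde u}\Big)\d x=0 .
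\]
Hence $\L$ is symmetric on $\D$, and~\eqref{E:ELL} and the equality in~\eqref{E:ENERGY} hold on all of $\D$.

If $u_n\in\D$ converges to $u$ in the form norm, then $z_n$ is Cauchy in $H$ and $\psi_{u_n}\to\psi_u$ in $L^1_{\rm loc}$. Passing to the limit gives~\eqref{E:ENERGY} and~\eqref{E:ELL}. For $u\in\mathrm D(\L)$ it also gives $\langle\L u,\tilde u\rangle=\langle z,\T\tilde u\rangle$, which is the statement on eigenfunctions.

For a regular galaxy $\rho$ is bounded, so $u\mapsto v\cdot\nabla\psi_u$ is bounded on $H$. The space $C_c^2(\Omega')$ is dense and invariant under the flow, so it is a core for $\T^2$. The last claim follows.
\end{proof}

\section{Generic absence of eigenfunctions}\label{S:ABSENCE}

\subsection{The resonance condition}

\begin{lemma}\label{L:RES}
Let $\L u=\omega^2u$ with $\omega>0$, and let $\psi$ be a coefficient of $\psi_u$ of degree $l$. If a non-circular orbit in $\Omega'$ satisfies~\eqref{E:RES}, then
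\begin{equation}\label{E:J}
J(\psi):=\int_0^{T/2}\psi(r(t))\cos\big(\omega t+p\,\vartheta(t)\big)\d t=0 .
\end{equation}
\end{lemma}

\begin{proof}
By Lemma~\ref{L:L}, the function $\zeta:=-u-iz/\omega\in H$ solves $(\T+i\omega)\zeta=\psi_u$. In the coordinates~\eqref{E:COORD}, its trace $\zeta_0(\eta,L,Q)$ at $t=0$ is therefore locally square integrable, and
\[
e^{i\omega T}\zeta_0(\eta,L,QR_\Theta)-\zeta_0(\eta,L,Q)=\int_0^Te^{i\omega t}\,\psi_u\big(r(t)\,QR_{\vartheta(t)}e_1\big)\d t .
\]
Let $\psi=\psi^{\mathcal Y}$, and set $Z(Q):=\int_0^{2\pi}\mathcal Y(QR_\beta e_1)e^{-ip\beta}\d\beta$. Then $Z(QR_\beta)=e^{ip\beta}Z(Q)$. For any element $\mathcal Y'$ of the basis, the Funk-Hecke formula gives
\[
\int\mathcal Y'(Qe_1)\overline{Z(Q)}\d Q=c\,\delta_{\mathcal Y\mathcal Y'},\qquad c=\frac1{4\pi}\int_0^{2\pi}P_l(\cos\beta)e^{ip\beta}\d\beta .
\]
Here $c>0$, since $P_l(\cos\beta)$ is a combination of the $e^{ip\beta}$, $p=-l,-l+2,\dots,l$, with positive coefficients. Pairing the equation for $\zeta_0$ with $Z$ yields
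\[
\big(e^{i(\omega T+p\Theta)}-1\big)A(\eta,L)=c\int_0^T\psi(r(t))\,e^{i(\omega t+p\vartheta(t))}\d t,\qquad A\in L^2_{\rm loc}.
\]
The right-hand side is continuous in $(\eta,L)$, and the bracket on the left is $C^1$. Suppose the right-hand side were non-zero at a zero $(\eta_0,L_0)$ of the bracket. Then $|A|\ge c'|(\eta,L)-(\eta_0,L_0)|^{-1}$ nearby, which is not square integrable in two dimensions. So the integral vanishes on resonant orbits. There the integrand is $T$-periodic, $r(t)$ is even and $\vartheta(t)$ is odd, and~\eqref{E:J} follows.
\end{proof}

\subsection{An Abel equation}

For a regular galaxy and $0\le r\le a<R$, let
\[
t(r,a):=\int_r^a\frac{\d s}{\sqrt{2U(a)-2U(s)}},\qquad T_a:=2t(0,a),\qquad
J^a(\psi):=\int_0^a\frac{\psi(r)\cos(\omega t(r,a))}{\sqrt{2U(a)-2U(r)}}\d r .
\]
These are the time of fall, the period, and the integral~\eqref{E:J} for the radial orbit with apocentre $a$.

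\begin{lemma}\label{L:ABEL}
The period $T_a$ is strictly increasing in $a$. Suppose that $10\,\omega^2<\gamma(0)^2$, that $|\psi(r)|\le Cr^{-1/2}$, and that $J^a(\psi)=0$ for almost every $a\in\,]0,R[$. Then $\psi=0$ almost everywhere on $]0,R[$.
\end{lemma}

\begin{proof}
With $x=r/a$ we have
\[
t(r,a)=\int_x^1\frac{\d\sigma}{\sqrt{2W}},\qquad W(\sigma,a):=\int_\sigma^1s\,\gamma(as)^2\d s\ge\tfrac12\gamma(a)^2(1-\sigma^2).
\]
The density is strictly decreasing on $[0,R]$, so $r(\gamma^2)'=4\pi\rho-3\gamma^2\in[-3\gamma^2,0[$. Hence $0<-a\pa_aW\le3W$. This proves the monotonicity of $T_a$. It also gives
\[
t\le\frac{\arccos x}{\gamma(a)},\qquad 0\le a\,\pa_at\le\frac{x}{\gamma(a)\sqrt{1-x^2}}+\frac32\,t,
\]
and therefore $t\,a\,\pa_at\le(1+\frac38\pi^2)\gamma(a)^{-2}\le5\gamma(a)^{-2}$.

Now use the variables $\xi=U(r)-U(0)$ and $\Xi=U(a)-U(0)$. Since $\mathrm d\Xi/\mathrm da=a\gamma(a)^2$ and $\Xi\le\frac12\gamma(0)^2a^2$,
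\begin{equation}\label{E:TDT}
|t\,\pa_\Xi t|\le\frac{5\,\gamma(0)^2}{2\,\gamma(a)^4\,\Xi}.
\end{equation}
Let $q(\xi):=\psi(r)/U'(r)$ and $P(\Xi):=\int_0^\Xi|q|\d\xi$. Then $P(\Xi)\le C\,\Xi^{1/4}$. Multiply the hypothesis at level $\Xi'$ by $(\Xi-\Xi')^{-1/2}$ and integrate over $0<\Xi'<\Xi$. This gives
\[
\int_0^\Xi q(\xi)\,N(\xi,\Xi)\d\xi=0,\qquad N(\xi,\Xi):=\int_0^1\frac{\cos\big(\omega\,t(\xi,\xi+\sigma(\Xi-\xi))\big)}{\sqrt{\sigma(1-\sigma)}}\d\sigma .
\]
We have $N(\xi,\xi)=\pi$. Since $\sigma/(\xi+\sigma(\Xi-\xi))\le1/\Xi$ and $\gamma$ is decreasing,~\eqref{E:TDT} gives
\[
|\pa_\Xi N|\le\frac{\pi\beta(\Xi)}{\Xi},\qquad \beta(\Xi):=\frac{5\,\omega^2\gamma(0)^2}{2\,\gamma(a)^4}.
\]
Differentiating the integral identity yields $P'\le\beta P/\Xi$ almost everywhere. By assumption $\beta\le\beta_0<\frac14$ near $\Xi=0$. There $\Xi^{-\beta_0}P$ is non-increasing and tends to $0$ as $\Xi\to0$, so $P=0$ near $0$. Gr\"onwall's inequality then gives $P\equiv0$.
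\end{proof}

\subsection{The effect of a light nucleus}

For $N\in\mathbb N$, let $\B_N\subset\G$ be the set of galaxies which have a real eigenfunction $u$ such that
\[
\L u=\omega^2u,\qquad \tfrac1N\le\omega\le N,\qquad \|\L^{1/2}u\|=1,\qquad \sup_{r\ge1/N}|\psi(r)|\ge\tfrac1N
\]
for some coefficient $\psi$ of $\psi_u$ of degree $l\le N$. Outside $\bigcup_N\B_N$, every eigenfunction with a positive eigenvalue has $\psi_u=0$.

For a regular galaxy $G$ and $\eps>0$, let $\N(G,\eps)$ be the set of $\tilde G\in\G$ with $d(\tilde G,G)<\eps$ for which there is $\mu\in\,]0,\eps[$ such that
\begin{equation}\label{E:NUC}
\sup_{r\ge\eps\mu}\frac{|\tilde m(r)-m(r)-\mu|}{m(r)+\mu}<\eps .
\end{equation}
Such a galaxy looks like $G$ with an additional mass $\mu$ inside the radius $\eps\mu$. The set $\N(G,\eps)$ is open by Lemma~\ref{L:BASIC}, and it is non-empty by Lemma~\ref{L:NUCLEUS} below.

\begin{theorem}\label{T:NUCLEUS}
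Let $G$ be a regular galaxy with $\gamma(0)^2>10N^2$. Then $\N(G,\eps)\cap\B_N=\emptyset$ for some $\eps>0$.
\end{theorem}

\begin{proof}
Suppose that $G_j\in\N(G,\eps_j)\cap\B_N$ with $\eps_j\to0$. Let $\mu_j$, $\omega_j$ and $\psi_j$ be the corresponding masses, frequencies and coefficients. After passing to a subsequence, the degree $l$ is fixed and $\omega_j\to\omega\in[\frac1N,N]$. Constants below do not depend on $j$. We shall use that $m(r)\asymp r^3$ on $]0,2R]$.

\smallskip
\emph{Step 1. Bounds on $\psi_j$.} Let $r_j:=\mu_j^{1/3}$. We claim that there are $\alpha_j\in\R$, with $\alpha_j=0$ if $l\ge2$, such that
\begin{equation}\label{E:SPLIT}
\psi_j=\alpha_jU_j'\,\mathbf 1_{r<r_j}+\psi_j^\flat,\qquad |\psi_j^\flat(r)|\le Cr^{-1/2},\qquad \eps_j\mu_j\le r\le2R .
\end{equation}
By~\eqref{E:ENERGY} we have $D_l(\psi_j)\le4\pi$.

If $l\ge2$, this bounds $\int\psi_j^2\d r$. Since $|U_j''|\le2U_j'/r$, it also bounds $\int r^2\psi_j'^2\d r$. Hence $r\psi_j^2\le C$.

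If $l=1$, put $\xi_j:=\psi_j/U_j'$. By Cauchy-Schwarz,
\[
|\xi_j(r)-\xi_j(r')|^2\le4\pi\Big|\int_{r'}^r\frac{s^2}{m_j(s)^2}\d s\Big| .
\]
The eigenfunction is orthogonal to the $v_i$, so $\xi_j(R_j)=0$ by~\eqref{E:DIPOLE}. On $[r_j,2R]$ we have $m_j\asymp r^3$, so $|\xi_j|\le Cr^{-3/2}$ and $U_j'\le Cr$. On $[\eps_j\mu_j,r_j]$ we have $m_j\asymp\mu_j$. With $\alpha_j:=\xi_j(\eps_j\mu_j)$ we get there $|\xi_j-\alpha_j|\le Cr^{3/2}/\mu_j$ and $U_j'\le C\mu_j/r^2$. This proves~\eqref{E:SPLIT}.

By~\eqref{E:ELL}, the $\psi_j$ are bounded in $H^2(\delta,2R)$ for each $\delta>0$. Along a subsequence, $\psi_j\to\psi$ in $C^1_{\rm loc}(]0,2R])$, and $|\psi|\le Cr^{-1/2}$. If $l=1$, then $\psi(R)=\psi'(R)=0$.

\smallskip
\emph{Step 2. Nearly radial orbits.} Fix $a\in\,]0,R[$ and put $v_0:=\sqrt{2y(0)-2y(a)}$. Consider the orbit of $G_j$ with $\eta=y(a)$ and $L=\lambda\mu_j$. All limits in this step are uniform for $\lambda$ in compact subsets of $]0,\infty[$.

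Integrating~\eqref{E:NUC} from $R_j$ gives $y_j=y+\mu_j/r+o(1)(1+\mu_j/r)$ on $[\eps_j\mu_j,2R]$. Together with~\eqref{E:NUC}, this shows that
\[
w_j^2(r)\to2y(r)-2y(a),\qquad w_j^2(\mu_js)\to v_0^2+\frac2s-\frac{\lambda^2}{s^2},
\]
locally in $C^1$ for $0<r<2R$ and for $s>0$ respectively. Each limit has exactly one zero, at $r=a$ and at $s=s_-$, and these zeros are simple. So $r_+\to a$ and $r_-/\mu_j\to s_-$. By concavity in $1/r$, we have $w_j^2\ge c>0$ on $[2s_-\mu_j,a/2]$. It follows that, for small $\delta$ and large $\Lambda$,
\begin{equation}\label{E:TAILS}
\int_{r_-}^\delta\frac{\d r}{r^{1/2}w_j}\le C\sqrt\delta+o(1),\qquad \int_{\Lambda\mu_j}^{r_+}\frac{L\d r}{r^2w_j}\le\frac C\Lambda+o(1).
\end{equation}
Consequently $T_j\to T_a$, and
\[
\Theta_j\to2\int_{s_-}^\infty\frac{\lambda\d s}{s^2\sqrt{v_0^2+2/s-\lambda^2/s^2}}=\pi+2\arctan\frac1{\lambda v_0}.
\]
As $\lambda$ varies, this limit runs monotonically through $]\pi,2\pi[$.

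\smallskip
\emph{Step 3. Resonance at almost every energy.} Suppose that $\omega T_a\notin\pi\Z$. By Lemma~\ref{L:ABEL} this excludes only finitely many $a$.

If $l$ is even, take $p=2$. If $l$ is odd, take $p=1$ or $p=-1$ according as $\omega T_a$ lies in $]0,\pi[$ or in $]\pi,2\pi[$ modulo $2\pi$. In every case the open interval $\omega T_a+p\,]\pi,2\pi[$ contains a multiple of $2\pi$. By Step~2 and the intermediate value theorem, for large $j$ there is $\lambda_j$, in a fixed compact set, for which $\omega_jT_j+p\Theta_j\in2\pi\Z$.

Let $J_j$ be the functional~\eqref{E:J} of this orbit. Lemma~\ref{L:RES} gives $J_j(\psi_j)=0$. On $r\ge\delta$ the orbit converges to the radial orbit of $G$, and $\vartheta\to0$ there by~\eqref{E:TAILS}. So~\eqref{E:SPLIT} and~\eqref{E:TAILS} give
\begin{equation}\label{E:LIMJ}
J_j(\psi_j^\flat)\to J^a(\psi).
\end{equation}

\smallskip
\emph{Step 4. Conclusion.} If $l\ge2$, we have shown that $J^a(\psi)=0$ for almost every $a$. Lemma~\ref{L:ABEL} gives $\psi=0$ on $]0,R]$.

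Let $l=1$. The function $X=re^{ip\vartheta}$ solves $\ddot X=-U_j'e^{ip\vartheta}$, and $Xe^{i\omega_jt}$ is $T_j$-periodic by resonance. Integrating $(\ddot X+\omega_j^2X)e^{i\omega_jt}$ over a period gives $J_j(U_j'-\omega_j^2r)=0$. Put $\chi:=U'-\omega^2r$. Since $U_j'\le Cr$ on $[r_j,2R]$, the argument for~\eqref{E:LIMJ} shows that
\[
J_j(U_j'\mathbf 1_{r<r_j})=-J_j(U_j'\mathbf 1_{r\ge r_j}-\omega_j^2r)\to-J^a(\chi).
\]
Along the radial orbit $U'=-\ddot r$, and therefore
\[
J^a(\chi)=\big[-\dot r\cos\omega t-\omega r\sin\omega t\big]_{t=0}^{T_a/2}=v_0\cos(\omega T_a/2)\ne0 .
\]
Now $J_j(\psi_j)=0$ and~\eqref{E:LIMJ} force $\alpha_j$ to converge to a number $\alpha$ with $J^a(\psi-\alpha\chi)=0$. The $\alpha_j$ do not depend on $a$, so this holds with the same $\alpha$ for almost every $a$. Lemma~\ref{L:ABEL} gives $\psi=\alpha\chi$ on $]0,R]$.

If $\chi(R)=0$, then $\omega=\gamma(R)$ and $\chi'(R)=-3\gamma(R)^2\ne0$. So $\chi$ and $\chi'$ do not both vanish at $R$, whereas $\psi$ and $\psi'$ do. Hence $\alpha=0$.

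In both cases $\psi=0$ on $]0,R]$. Since $|\psi_j|$ is non-increasing beyond $R_j$, we obtain $\sup_{r\ge1/N}|\psi_j|\to0$. This contradicts $G_j\in\B_N$.
\end{proof}

\section{Principal gap analysis}\label{S:GAP}

In this section the galaxy is regular. By Lemma~\ref{L:ORBITS}, the precession frequency attains a minimum $\varpi_*>0$ on the orbits with $\eta\ge0$.

\subsection{A Birman-Schwinger principle with Dirichlet conditions}

Let $\Psi=\psi(r)x_3/r\in H$. Along an orbit, $x_3/r=\operatorname{Re}(ce^{i\vartheta})$ with $c=Q_{31}-iQ_{32}$. The averages of $|c|^2$ and $c^2$ over $SO(3)$ are $\frac23$ and $0$. Expand $\psi(r(t))e^{i\vartheta(t)}=\sum_{n\in\Z}\hat\psi_ne^{i\nu_nt}$, where
\[
\nu_n=\frac{\Theta+2\pi n}T,\qquad \hat\psi_n=\frac2T\int_0^{T/2}\psi(r(t))\cos(\vartheta(t)-\nu_nt)\d t .
\]
For a bounded even Borel function $b$, the coordinates~\eqref{E:COORD} give
\begin{equation}\label{E:SPEC}
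\langle b(i\T)\Psi,\Psi\rangle=\frac{8\pi^2}3\iint\sum_nb(\nu_n)|\hat\psi_n|^2\,T\,\varphi'(\eta)\,L\d L\d\eta .
\end{equation}
Since $\pi\le\Theta<2\pi$, we have $|\nu_n|\ge|\nu_{-1}|=\varpi$. So the spectral measure of $\Psi$ avoids $]-\varpi_*,\varpi_*[$. For $0\le\omega<\varpi_*$, the operator $B_\omega:=\T^2(\T^2+\omega^2)^{-1}$ is therefore defined on all such $\Psi$. It corresponds to $b(\nu)=\nu^2/(\nu^2-\omega^2)>0$.

Let $\mathcal X$ be the space of functions $\psi(r)x_3/r$ in $H^1_0(|x|<R)$, and set
\[
M_\omega:=\sup_{\Psi\in\mathcal X\setminus\{0\}}\frac{4\pi\langle B_\omega\Psi,\Psi\rangle}{\|\nabla\Psi\|_{L^2}^2}.
\]

\begin{prop}\label{P:BS}
Suppose that $M_{\omega_1}>1$ for some $\omega_1<\min\{\varpi_*,\gamma(R)\}$. Then $\L$ has an eigenvalue $\omega^2\in\,]0,\omega_1^2[$ with an eigenfunction $u$ such that $\psi_u\in\mathcal X\setminus\{0\}$.
\end{prop}

\begin{proof}
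The embedding $\mathcal X\subset H$ is compact because $V$ is bounded. So $M_\omega$ is attained, and it is continuous in $\omega$. For $\Psi\in\mathcal X\setminus\{0\}$, the computation in Lemma~\ref{L:L} gives
\[
\|\nabla\Psi\|^2_{L^2}-4\pi\|\Psi\|^2=\tfrac{4\pi}3D_1(\psi).
\]
This is positive, since $U'(R)\ne0$ and so $\psi$ is not a multiple of $U'$. Thus $M_0<1$, and $M_\omega=1$ for some $\omega\in\,]0,\omega_1[$.

By rotation equivariance, $\int\varphi'B_\omega\Psi\d v$ is again a radial function times $x_3/r$. So a maximiser $\Psi$ lies in $H^2(|x|<R)$ and solves
\begin{equation}\label{E:DIR}
\Delta\Psi=-4\pi\int\varphi'\,B_\omega\Psi\d v\qquad\text{for }|x|<R .
\end{equation}
Equation~\eqref{E:DIR} has the explicit solution
\[
\Psi_0:=\pa_3U-\omega^2x_3=-(\T^2+\omega^2)x_3 .
\]
Indeed, $B_\omega\Psi_0=-\T^2x_3=\pa_3U$ and $\Delta\Psi_0=-V\pa_3U$. This is the rigid oscillation familiar from Kohn's theorem~\cite{Ko}.

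Since $B_\omega$ is symmetric, Green's formula for $\Psi$ and $\Psi_0$ gives $(\gamma(R)^2-\omega^2)\psi'(R)=0$. Hence $\psi'(R)=0$, and $\Psi$, extended by zero, solves the Poisson equation~\eqref{E:DIR} in all of $\R^3$.

Put $u:=-\T(\T^2+\omega^2)^{-1}\Psi$. This function lies in $\H$, and it lies in $\mathrm D(\T^2)$ because $\T\Psi=v\cdot\nabla\Psi\in H$. Since $\T u=-B_\omega\Psi$, we have $\psi_u=\Psi$. Therefore $\L u=-\T(1-B_\omega)\Psi=\omega^2u$.
\end{proof}

\subsection{Existence of pure oscillations for $k\le\frac12$}

\begin{theorem}\label{T:SLOSH}
Suppose that $\varphi(s)=\eps s^k$ near $s=0$ with $0<k\le\frac12$. Suppose also that $\varpi_*<\gamma(R)$ and that $\varpi_*$ is attained on an orbit with $0<r_-<r_+$. Then the hypothesis of Proposition~\ref{P:BS} holds. It continues to hold for all regular galaxies whose profile and central value are close enough.
\end{theorem}

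\begin{proof}
Let $(\eta_*,L_*)$ be the minimising orbit. Its apocentre is less than $R$, because $L_*>0$. Choose $\psi\in C_c^\infty(]0,R[)$ non-negative, positive at this apocentre and supported close to it. Then $\hat\psi_{-1}\ne0$ near $(\eta_*,L_*)$.

The function $\varpi$ is $C^2$ near $(\eta_*,L_*)$. If $\eta_*>0$, then $\varpi-\varpi_*\le C|(\eta,L)-(\eta_*,L_*)|^2$. If $\eta_*=0$, then $\varpi-\varpi_*\le C(\eta+(L-L_*)^2)$. In both cases
\[
\iint\frac{\varphi'(\eta)}{\varpi-\varpi_*}\d L\d\eta=\infty
\]
over every neighbourhood of $(\eta_*,L_*)$. In the first case the divergence is logarithmic. In the second case the integral is at least $c\int_0\eta^{k-3/2}\d\eta$, which is infinite since $k\le\frac12$.

By monotone convergence, there are $\omega_1<\varpi_*$ and a compact set $\mathcal C$ of non-circular orbits with $\eta>0$ and $L>0$ such that
\begin{equation}\label{E:BIG}
4\pi\cdot\frac{8\pi^2}3\iint_{\mathcal C}\frac{\varpi^2}{\varpi^2-\omega_1^2}|\hat\psi_{-1}|^2\,T\,\varphi'\,L\d L\d\eta>\|\nabla\Psi\|^2_{L^2}.
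\end{equation}
All other contributions to~\eqref{E:SPEC} are non-negative, so $M_{\omega_1}>1$. By Lemma~\ref{L:ORBITS}, the strict inequalities~\eqref{E:BIG} and $\omega_1<\min\{\varpi_*,\gamma(R)\}$ persist under small changes of $\varphi\in\Phi$ and $y(0)$.
\end{proof}

\section{Proof of the main theorem}\label{S:PROOF}

We first show that a galaxy damps non-radial perturbations if and only if $\psi_u=0$ for every eigenfunction $u$ with a positive eigenvalue. Necessity is clear from the solution $\cos(\omega t)u$.

For sufficiency, fix $0<\delta<R$ and let $u\in\mathrm D(\L^{1/2})\cap\H_0$. By~\eqref{E:ENERGY} and~\eqref{E:DIPOLE}, the $L^2$ norm of $\psi_u$ on $\{\delta/2<|x|<3R\}$ is at most $C\|\L^{1/2}u\|$. By~\eqref{E:ELL}, the same holds for its $H^2$ norm on $\{\delta<|x|<2R\}$. Moreover $\psi_u$ is harmonic and decaying for $|x|>R$. Hence
\[
\Gamma\,\L^{1/2}u:=\nabla\psi_u\big|_{|x|>\delta},\qquad \Gamma\big|_{\ker\L\cap\H_0}:=0,
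\]
defines a compact operator $\Gamma\colon\H_0\to L^2(|x|>\delta)$. By assumption, $\Gamma$ vanishes on all eigenfunctions of $\L$ in $\H_0$.

The RAGE theorem~\cite[Ch.~5]{CFKS} states that if $A$ is self-adjoint, $\Gamma$ is compact and $\xi$ lies in the continuous subspace of $A$, then $\frac1\tau\int_0^\tau\|\Gamma e^{itA}\xi\|^2\d t\to0$. We apply it to $A=\pm\L^{1/2}$. Since
\[
\L^{1/2}u(t)=\cos(t\L^{1/2})\,\L^{1/2}u(0)+\sin(t\L^{1/2})\,\pa_tu(0),
\]
we obtain~\eqref{E:LD}.

\smallskip
\emph{Part (a).} By the criterion just proved, every galaxy outside $\bigcup_N\B_N$ damps. By Baire's theorem it suffices to show that each $\B_N\cap\G(\varphi_*,Y)$ is nowhere dense in $\G(\varphi_*,Y)$.

Let $\mathcal O$ be a non-empty open subset of $\G(\varphi_*,Y)$. It contains a regular galaxy. By Lemma~\ref{L:NUCLEUS}, it then contains a regular galaxy $G$ with $\gamma(0)^2>10N^2$. For small $\eps$, the relatively open set $\N(G,\eps)\cap\G(\varphi_*,Y)$ lies in $\mathcal O$. It is non-empty by Lemma~\ref{L:NUCLEUS}, and it misses $\B_N$ by Theorem~\ref{T:NUCLEUS}.

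\smallskip
\emph{Part (b).} Lemma~\ref{L:HALO} provides $\tilde f$ satisfying the hypotheses of Theorem~\ref{T:SLOSH}. That theorem and Proposition~\ref{P:BS} give the eigenfunction, for $\tilde f$ and for all nearby regular galaxies.

To obtain smooth examples, multiply $\tilde\varphi'$ by a smooth function with values in $]0,1]$ on $]0,\infty[$ which is flat at $0$ and equals $1$ on $[1/j,\infty[$. The primitives vanishing at $0$ belong to $\Phi\cap C^\infty(\R)$ and converge to $\tilde\varphi$ in $\Phi$. By elliptic regularity, the corresponding galaxies lie in $C_c^\infty(\R^6)$. \qed

\appendix
\section{Steady state theory}\label{S:APP}

\subsection{Adding a nucleus}

\begin{lemma}\label{L:NUCLEUS}
Let $G$ be a regular galaxy, $\eps>0$ and $Y\ge0$. Then $\N(G,\eps)$ contains regular galaxies with $\tilde\varphi=\varphi$ on $[0,Y]$ and with $\tilde\gamma(0)$ arbitrarily large.
\end{lemma}

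\begin{proof}
Choose a non-decreasing $\varphi_1\in C^\infty(\R)$ which vanishes on $]-\infty,0]$ and is locally uniformly close to $s_+$. By continuous dependence,~\eqref{E:ODE} with this profile has a regular solution $y_1$ with a zero. For $\sigma,b>0$, the function $\sigma y_1(r/b)$ solves~\eqref{E:ODE} with the profile $b^{-2}\sigma^{-1/2}\varphi_1(s/\sigma)$. Using this scaling we may assume that $y_1(r)=1/r-1$ for $r\ge1$.

Fix a large $\sigma>\max\{Y,3/\eps\}$ and put $Y_\sigma:=y(0)+\sigma$. Let $\tilde y$ be the regular solution with
\[
\tilde\varphi(s):=\varphi(s)+b^{-2}\sigma^{-1/2}\varphi_1\Big(\frac{s-Y_\sigma}\sigma\Big),\qquad \tilde y(0):=Y_\sigma+\sigma y_1(0).
\]
Since $\tilde\varphi=\varphi$ on $[0,Y_\sigma]$, the profile $\tilde\varphi$ is as close to $\varphi$ in $\Phi$ as we like, uniformly in $b$, once $\sigma$ is large. We now let $b\to0$. Then $\tilde\gamma(0)\to\infty$.

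In the variable $r/b$ the contribution of $\varphi$ to the equation is $O(b^2)$. So $\tilde y(b\,\cdot)\to Y_\sigma+\sigma y_1$ in $C^1([0,2])$. With $\mu:=\tilde m(2b)$, it follows that
\[
\mu=\sigma b\,(1+o(1)),\qquad \tilde y(2b)-\frac\mu{2b}=y(0)+o(1),\qquad \tilde y(2b)<Y_\sigma .
\]
For $r\ge2b$ only the profile $\varphi$ contributes, so
\[
\tilde y(r)-\frac\mu r=y(0)+o(1)-4\pi\int_{2b}^r\Big(s-\frac{s^2}r\Big)g(\tilde y(s))\d s .
\]
The function $y$ solves the same equation with $\mu=b=0$, and $g$ is Lipschitz on $]-\infty,Y_\sigma]$. Gr\"onwall's inequality gives $\tilde y-y-\mu/r\to0$ uniformly on $[2b,2R]$. Hence $\tilde y$ has a zero $\tilde R\to R$, and on $[2b,2R]$
\[
|\tilde m-m-\mu|\le Cb^3+o(1)\,r^3+C\mu r^2=o(1)\,(\mu+m).
\]
In the last step we used $m\asymp r^3$ and $\mu r^2\le\mu^{3/2}+\mu^{3/4}r^3$. Both masses are constant beyond $2R$, and $2b<\eps\mu$. So~\eqref{E:NUC} holds for small $b$.

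Finally, $\tilde m\le Cb\,(r/b)^3$ for $r\le2b$. Thus
\[
\|\nabla\tilde U-\nabla U\|_{L^2}^2=4\pi\int_0^\infty\frac{(\tilde m-m)^2}{r^2}\d r\le Cb+o(1)\to0 ,
\]
and $d(\tilde G,G)<\eps$ for small $b$.
\end{proof}

\subsection{Adding a halo}

\begin{lemma}\label{L:HALO}
Let $f$ be a regular galaxy, $\delta>0$ and $0<k\le\frac12$. There is a regular galaxy $\tilde f$ which satisfies the hypotheses of Theorem~\ref{T:SLOSH} and $\iint(1+|v|^2)|\tilde f-f|\d x\d v<\delta$.
\end{lemma}

\begin{proof}
By continuous dependence, we may first replace the profile of $f$ by a non-decreasing $\varphi_0\in C^\infty(\R)$ which vanishes on $]-\infty,0]$. Let $y_0$, $R_0$ and $M$ be the corresponding solution, radius and mass. For $R_1\ge8R_0$ put $s_0:=M/R_0-M/R_1$. Let $y_\eps$ be the regular solution with
\[
\varphi_\eps(s):=\varphi_0(s-s_0)+\eps s_+^k,\qquad y_\eps(0):=y_0(0)+s_0 .
\]
Then $\varphi_\eps\in\Phi$. As $\eps\to0$ we have $y_\eps\to y_0+s_0$ locally in $C^2$, and this limit equals $M/r-M/R_1$ for $r\ge R_0$. So the radius tends to $R_1$, and the distribution function converges uniformly with uniformly bounded support.

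Put $n:=k+\frac32\in\,]\frac32,2]$. The density satisfies $\rho_\eps\ge c_k\eps(y_\eps)_+^n$, with equality for $r\ge2R_0$ when $\eps$ is small. In the following, constants do not depend on $R_1$ or $\eps$, and $\eps$ is small depending on $R_1$.

\smallskip
\emph{Radial orbits.} By Lemma~\ref{L:ORBITS}, $\varpi=\pi/T\ge\gamma(R)/2\ge cR_1^{-3/2}$.

\smallskip
\emph{Circular orbits.} The condition $\eta\ge0$ reads $y_\eps\ge m/(2r)$, which forces $r\le\frac23R_1$. With $\bar r:=\max\{r,R_0\}$, we have $y_\eps\ge c/\bar r$ and $\gamma\le C\bar r^{-3/2}$ in this range. Since $\kappa\le2\gamma$,
\[
\varpi=\frac{4\pi\rho_\eps}{\kappa+\gamma}\ge c\,\eps\,\bar r^{\,3/2-n}\ge c_1\,\eps R_1^{3/2-n}.
\]

\smallskip
\emph{An eccentric orbit.} Take the orbit with $\eta=0$ and pericentre $2R_0$. As $\eps\to0$ it converges to a Kepler ellipse with semi-major axis $R_1/2$, eccentricity $e\ge\frac12$ and semi-latus rectum $r_0\le4R_0$. Hence
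\[
\Theta\to2\pi,\qquad T\to2\pi\sqrt{R_1^3/(8M)},\qquad L^2/r_--m(r_-)\to eM .
\]
On this ellipse $1-e\cos\vartheta=r_0/r$, which implies $\sin^2\vartheta\le2r_0/r$. So~\eqref{E:PREC} gives
\[
\limsup_{\eps\to0}\frac{2\pi-\Theta}\eps\le C\int_0^{R_1}r^{2-n}\,r^{-1/2}\d r\le CR_1^{5/2-n}.
\]
Therefore $\varpi\le C_1\eps R_1^{1-n}$ on this orbit.

\smallskip
Fix $R_1$ so large that $C_1R_1^{1-n}<c_1R_1^{3/2-n}$, and then take $\eps$ small. The eccentric orbit precesses more slowly than every circular and every radial orbit, and its precession frequency is less than $\gamma(R)$. So $\varpi_*<\gamma(R)$, and $\varpi_*$ is attained on an orbit with $0<r_-<r_+$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{An} V.~A. Antonov, Remarks on the problem of stability in stellar dynamics, \emph{Soviet Astron.} 4 (1961), 859--867.
\bibitem{BT} J. Binney, S. Tremaine, \emph{Galactic Dynamics}, 2nd ed., Princeton University Press, 2008.
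\bibitem{CL} S. Chaturvedi, J. Luk, Linear and nonlinear phase mixing for the gravitational Vlasov-Poisson system under an external Kepler potential, arXiv:2409.14626.
\bibitem{CFKS} H. Cycon, R. Froese, W. Kirsch, B. Simon, \emph{Schr\"odinger Operators}, Springer, 1987.
\bibitem{FP} J.-B. Fouvry, S. Prunet, Linear response theory and damped modes of stellar clusters, arXiv:2105.01371.
\bibitem{GB} O. Gerhard, J. Binney, Triaxial galaxies containing massive black holes or central density cusps, \emph{Mon. Not. R. Astron. Soc.} 216 (1985), 467--502.
\bibitem{HRSS} M. Had\v zi\'c, G. Rein, M. Schrecker, C. Straub, Damping versus oscillations for a gravitational Vlasov-Poisson system, arXiv:2301.07662.
\bibitem{HRS} M. Had\v zi\'c, G. Rein, C. Straub, On the existence of linearly oscillating galaxies, \emph{Arch. Ration. Mech. Anal.} 243 (2022), 611--696.
\bibitem{HS} M. Had\v zi\'c, M. Schrecker, On quantitative linear gravitational relaxation, arXiv:2505.14856.
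\bibitem{HBV} D. Heggie, P. Breen, A.~L. Varri, $l=1$: Weinberg's weakly damped mode in an $N$-body model of a spherical stellar system, arXiv:2002.00783.
\bibitem{Ko} W. Kohn, Cyclotron resonance and de Haas-van Alphen oscillations of an interacting electron gas, \emph{Phys. Rev.} 123 (1961), 1242--1244.
\bibitem{Ku} M. Kunze, \emph{A Birman-Schwinger Principle in Galactic Dynamics}, Birkh\"auser, 2021.
\bibitem{LB} J.~Y. Lau, J. Binney, Modes of a stellar system I: ergodic systems, arXiv:2104.07044.
\bibitem{LMR} M. Lemou, F. M\'ehats, P. Rapha\"el, Orbital stability of spherical galactic models, \emph{Invent. Math.} 187 (2012), 145--194.
\bibitem{LyB} D. Lynden-Bell, The stability and vibrations of a gas of stars, \emph{Mon. Not. R. Astron. Soc.} 124 (1962), 279--296.
\bibitem{Ma} S.~D. Mathur, Existence of oscillation modes in collisionless gravitating systems, \emph{Mon. Not. R. Astron. Soc.} 243 (1990), 529--536.
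\bibitem{MRV} M. Moreno, P. Rioseco, H. Van Den Bosch, Spectrum of the linearized Vlasov-Poisson equation around steady states from galactic dynamics, arXiv:2305.05749.
\bibitem{RR} T. Ramming, G. Rein, Spherically symmetric equilibria for self-gravitating kinetic or fluid models in the nonrelativistic and relativistic case: a simple proof for finite extension, \emph{SIAM J. Math. Anal.} 45 (2013), 900--914.
\bibitem{Si} B. Simon, Operators with singular continuous spectrum: I. General operators, \emph{Ann. of Math.} 141 (1995), 131--145.
\bibitem{Tr} S. Tremaine, Secular stability and instability in stellar systems surrounding massive objects, \emph{Astrophys. J.} 625 (2005), 143--155.
\bibitem{Wed} R. Weder, Galaxy dynamics, gravitational Vlasov-Poisson system, Landau damping, and scattering theory, arXiv:2501.04175.
\bibitem{Wei} M.~D. Weinberg, Weakly damped modes in star clusters and galaxies, \emph{Astrophys. J.} 421 (1994), 481--490.
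\end{thebibliography}

\end{document}
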